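# On the particle structure of the soliton sector for the $\phi^4_2$ model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solitons are expected to appear in quantum field theory as stable particles outside the vacuum sector. We prove this for the continuum $\phi^4_2$ model deep in its two-phase region. The antiperiodic spectrum begins with an isolated mass hyperbola, which persists in an infinite volume representation of non-zero topological charge. The soliton mass equals the surface tension and determines the asymptotic tunnelling amplitude between the two vacua.

## 1 Introduction

A quantum field theory with two vacua on the line should contain a particle that connects them. For the $\phi^4_2$ model the two vacua were obtained by Glimm, Jaffe and Spencer [GJS]. Fröhlich [F] then constructed soliton sectors, and Bellissard, Fröhlich and Gidas [BFG] bounded their energy from below by the surface tension. Schlingemann [Sc] extended the construction to other polynomials.

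These results do not show that the spectrum of a soliton sector begins with an isolated mass shell, which is the starting assumption of the general theory of charged particles [BF]. Isolated shells are known for solitons on a lattice [FM], [Ma]. In the continuum they are known in vacuum sectors: see [Ko] for the two-phase $\phi^4_2$ model and [O] for the $O(3)$ model. Stuart [St] derived the semiclassical dynamics of the kink with an infrared cutoff. To our knowledge, the existence of one-soliton states in the continuum $\phi^4_2$ model has remained open, even at weak coupling.

A related question concerns tunnelling. On a circle of length $\ell$ the two vacua should split by an amount proportional to $K_1(M\ell)$, where $M$ is the soliton mass and $K_1$ is the modified Bessel function. Formulas of this kind are known in physics [Mü], [KM]. Rigorous results cover lattice models [BI] and semiclassical upper bounds with a spatial cutoff [A].

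We address both questions by Nelson symmetry. Following Høegh-Krohn [HK], Gérard and Jäkel [GeJ] read one Euclidean measure both as a thermal theory on the line and as a vacuum theory on the circle. They transferred spectral information from the second to the first. We apply this exchange to tilted tori with a sign twist. The thermal trace of the soliton sector then becomes a difference of two vacuum terms on the circle. It is proportional to the volume up to a small error, and this excludes continuous mass spectrum at low energy.

Two other ideas are borrowed. The doubling argument in Proposition 3.2 is the finite-size method of the recent proof of the Haldane gap; see Grover [Gr], who also treats twists and nearly degenerate ground states. Polynomials in the transfer matrix were used to analyse particle states by Barata and Fredenhagen [BaF].

### 1.1 Content of the paper

Section 2 describes the model on the circle. Section 3 introduces the Euclidean measures and derives the basic estimates in the two-phase region. Section 4 contains the two theorems and their proofs. Section 5 lists what remains open.

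## 2 The $\phi^4_2$ model on the circle

### 2.1 Preliminary material

**The interaction.** Let $G=(1-\nabla^2)^{-1}$ on $\mathbb R^2$. In every geometry, Wick ordering refers to $G$. For $v\ge1$ set
$$\mathcal P(\phi)=\frac1{8v^2}(\phi^2-v^2)^2-\frac12\phi^2 .$$
Together with the free mass term, this is a double well with minima $\pm v$ and curvature $1$. Large $v$ means weak coupling in the two-phase region.

**The Hamiltonians.** Let $\mathcal H^\pm_\ell$ be the Fock space of the field of mass $1$ with $\phi(x+\ell)=\pm\phi(x)$. Denote the free Hamiltonian by $H_0$, the momentum by $P$ and the reflection $\phi\to-\phi$ by $\Theta$. On $\mathcal H_\ell^-$ the spectrum of $P$ lies in $(\pi/\ell)\mathbb Z$. Including the free Casimir energy, put
$$H^\pm_\ell=H_0+\int_0^\ell:\!\mathcal P(\phi(x))\!:\,dx-\frac1\pi\sum_{n\ge1}\frac{(\pm1)^n}{n}K_1(n\ell).$$

We use the following standard facts [GJ], [Si], [GRS]. The operators $e^{-sH^\pm_\ell}$ are trace class and positivity improving on the Gaussian $L^2$ space. The ground state is therefore simple, with $P=0$ and $\Theta=1$. For $\ell\ge1$ and a suitable $t_0$,
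$$|P|\le H_0\le 2H^\pm_\ell+C\ell,\qquad \|e^{-t_0H^+_\ell}\|_{L^2\to L^4}\le e^{C\ell}.\tag{2.1}$$
These linear bounds hold for both signs, since both covariances are dominated by the Neumann covariance.

### 2.2 Local observables

Let $\mathcal R(I)$ be the local von Neumann algebras of the model on the line, and let $\alpha_{t,x}$ be the interacting space-time translations. If $\bar I\subset(-\ell/2,\ell/2)$, then $\mathcal R(I)$ acts normally on $\mathcal H^\pm_\ell$. By finite propagation speed, $e^{i(tH^\pm_\ell-xP)}$ implements $\alpha_{t,x}$ on $\mathcal R(I)$ as soon as $\ell$ is large enough, depending on $I,t,x$. The proofs [GJ] are local and do not involve the boundary condition.

Let $\mathfrak A$ be the $C^*$-algebra generated by the local observables on which $\alpha$ acts norm continuously.

As order parameter we take $A=\operatorname{sgn}\phi(h)$, where $0\le h\in C_0^\infty(-1,1)$ and $h\neq0$. Its translates are denoted by $A_x$. On $\mathcal H^-_\ell$ one has $A_{x+\ell}=-A_x$.

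## 3 Euclidean approach

### 3.1 Measures on twisted tori

Let $\Lambda\subset\mathbb R^2$ be a lattice with cell area $|\Lambda|$, and let $\epsilon:\Lambda\to\{\pm1\}$ be a character. Let $\mathbb E$ be the Gaussian expectation with covariance $\sum_{u\in\Lambda}\epsilon(u)G(\cdot+u)$. With $V=\int_{\mathbb R^2/\Lambda}:\!\mathcal P(\phi)\!:$ define
$$Z(\Lambda,\epsilon)=Z_0(\Lambda,\epsilon)\,\mathbb E\,e^{-V},\qquad \log Z_0(\Lambda,\epsilon)=\frac{|\Lambda|}{2\pi}\sum_{u\ne0}\epsilon(u)\frac{K_1(|u|)}{|u|}.$$

**Nelson symmetry.** Suppose that $u=(0,\ell)$ and $w=(s,b)$ generate $\Lambda$, with $s>0$ and $\epsilon(w)=(-1)^j$. Then
$$Z(\Lambda,\epsilon)=\operatorname{Tr}\bigl(\Theta^je^{-sH_\ell^{\epsilon(u)}}e^{ibP}\bigr).\tag{3.1}$$
For the free field this is Poisson summation, and the interaction is added by the Feynman–Kac–Nelson formula. The left side is invariant under rotations. Hence *any primitive vector of $\Lambda$ may serve as the spatial circle*.

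For $b=0$ we write $Z^{\epsilon(u)\epsilon(w)}(s,\ell)$. These numbers are positive, and
$$Z^{\epsilon\epsilon'}(s,\ell)=Z^{\epsilon'\epsilon}(\ell,s).\tag{3.2}$$

Let $X$ be a bounded function of the field in a slab of width $r$ parallel to the chosen circle. Inserting $X$ into the integral replaces a factor $e^{-rH}$ in (3.1) by an operator $\hat X$. Positivity of the kernel gives $\|\hat X\|\le\|X\|_\infty\|e^{-rH}\|$. If $X$ is even, then $\hat X$ commutes with $\Theta$.

We also use the hypercontractive tail bound for a polynomial $X$ of degree $k$ in a Gaussian field:
$$\operatorname{Prob}(|X|>t\|X\|_2)\le C_ke^{-c_kt^{2/k}}.\tag{3.3}$$

### 3.2 The two-phase region

Write $A(t)$ for the order parameter at Euclidean time $t$. The first lemma is Laplace's method; compare [GST].

**Lemma 3.1.** *Fix a rectangular torus and let $v\to\infty$. Then $Z^{++}\to2Z_0^{++}$, and the other three partition functions tend to $0$. The normalized periodic expectation of $A(0)A(r)$ tends to $1$.*

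**Proof.** Put $\xi_k=v^{-k}\int:\!\phi^k\!:$ for $k=1,\dots,4$. If $\epsilon$ is non-trivial, keep only $k=2,4$. By the large deviation theorem for Wiener chaos [HW], $\xi$ satisfies a large deviation principle with speed $v^2$ and good rate function
$$I(\xi)=\inf\Bigl\{\tfrac12\int(|\nabla g|^2+g^2)\ :\ \int g^k=\xi_k\Bigr\}.$$
The variable $v^{-2}V$ is an affine function of $\xi$. With a momentum cutoff $N$, the interaction is bounded below by $-C(v^2+\log^2N)$ and approximates $V$ uniformly in $v$. Nelson's estimate therefore gives $\mathbb Ee^{-2V}\le Ce^{Cv^2}$. So Varadhan's upper bound applies, with the action
$$S(g)=\int\tfrac12|\nabla g|^2+\tfrac18(g^2-1)^2 .$$

The sublevel sets of $S$ are compact in $L^4$, and its only zeros are $g=\pm1$. A twist excludes both zeros, so the twisted partition functions tend to $0$. In the periodic case, for each small $\delta>0$, only the two disjoint events
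$$\mathcal N_\pm=\Bigl\{\Bigl|\int:\!(\phi\mp v)^k\!:\Bigr|<\delta v^k,\ k=1,\dots,4\Bigr\}$$
contribute in the limit.

On $\mathcal N_+$ substitute $\phi=v+\psi$. The Cameron–Martin formula turns the weight into $e^{-W}$, where
$$W=\frac1{2v}\int:\!\psi^3\!:+\frac1{8v^2}\int:\!\psi^4\!:.$$
On this event $|W|\le\delta v^2$. For $t\le\delta v^2$, (3.3) gives $\operatorname{Prob}(|W|>t)\le Ce^{-c\delta^{-1/3}t}$. Thus $e^{-W}1_{\mathcal N_+}$ is bounded in $L^2$ if $\delta$ is small. It tends to $1$ in probability, and so do $A(0)$ and $A(r)$. The event $\mathcal N_-$ is symmetric. □

**Proposition 3.2.** *There are $v_0$ and positive constants $C,\kappa,\ell_*$ such that, for each $v\ge v_0$, the following holds after a constant has been added to $\mathcal P$.*

*For $\ell\ge\ell_*$, the two lowest eigenvalues $E_e(\ell)<E_o(\ell)$ of $H^+_\ell$ are simple. Their eigenvectors $\Omega_e,\Omega_o$ are even and odd, respectively, and have momentum $0$. If $\Pi$ projects onto their span and $s\ge\kappa^{-1}\log\ell$, then*
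$$|E_e|+|E_o|\le Ce^{-\kappa\ell},\qquad \operatorname{Tr}(\Pi^\perp e^{-sH^+_\ell})+\operatorname{Tr}e^{-sH^-_\ell}\le C\ell e^{-\kappa s}.\tag{3.4}$$

**Proof.** The constant $\kappa$ may decrease during the proof. Consider the Kramers–Wannier sum
$$Y(s,\ell)=\tfrac12\sum_{\epsilon,\epsilon'}Z^{\epsilon\epsilon'}(s,\ell).$$
It is symmetric in $s,\ell$. It is also the trace of $e^{-s(H^+_\ell\oplus H^-_\ell)}$ on the even subspace. By (3.2), $Z^{-+}\le Z^{++}$, so the lowest eigenvalue on this subspace is $E_e(\ell)$. Set
$$w=\log Y+sE_e,\qquad f=e^w-1,\qquad \rho(s,\ell)=2\log Y(s,\ell)-\log Y(2s,\ell).$$
The spectral representation gives $0\le w\le\rho\le2w$, and $f(qs,\ell)\le f(s,\ell)^q$ for $q\ge1$. In particular
$$\rho(2s,\ell)\le3\rho(s,\ell)^2\quad\text{if }\rho(s,\ell)\le0.3.\tag{3.5}$$

*Doubling.* The expression $\rho(s,2\ell)-2\rho(s,\ell)$ is symmetric in $s,\ell$. Hence, if $\delta=\rho(L,2L)\le0.01$,
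$$\rho(L,4L)\le2\rho(L,2L)+\rho(2L,2L)\le3\delta,\qquad \rho(2L,4L)\le27\delta^2 .$$
Choose $L_0$ so that the free field has $\rho(L_0,2L_0)<0.01$. By Lemma 3.1, the same inequality holds in our model for large $v$. Iteration gives $\rho(L,2L)\le\frac12e^{-L/L_0}$ for all $L=2^kL_0$. We call these lengths dyadic when $k\ge1$. For dyadic $L$ it follows that
$$f(s,L)\le e^{-s/L_0}\qquad(s\ge L/2).$$

By symmetry of $Y$,
$$2L\bigl(E_e(2L)-2E_e(L)\bigr)=\rho(L,2L)-2w(2L,L)+w(2L,2L).$$
So $E_e(L)/L$ converges. We subtract the limit from $\mathcal P$, and then $|E_e(L)|\le Ce^{-\kappa L}$. Using $L$ as the spatial circle gives
$$|\log Y(L,\ell)|\le C\ell e^{-\kappa L}\qquad(\ell\ge L/2).$$

For arbitrary large $\ell$, apply this to $L$ and $2L$, with dyadic $L\in(\ell/2,\ell]$. Then $\rho(L,\ell)$, $w(L,\ell)$ and $E_e(\ell)$ are all $O(e^{-\kappa\ell})$. For $s\le\ell$, choose dyadic $L\in(s/2,s]$ to obtain $w(s,\ell)\le w(L,\ell)\le C\ell e^{-\kappa s}$. The power inequality for $f$ covers $s\ge\ell$. This proves (3.4) on the even subspaces.

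*The odd subspaces.* Since $Z^{\pm-}>0$, each odd trace is at most the corresponding even trace. This proves the bound on $H^-_\ell$.

For $H^+_\ell$, the two traces differ by $Z^{+-}(s,\ell)=Z^{-+}(\ell,s)$, which is $O(e^{-\kappa\ell})$ at $s=\ell$ and $s=2\ell$. Let $y_1\ge y_2\ge\dots$ be the odd eigenvalues of $e^{-\ell(H^+_\ell-E_e)}$. Both $\sum y_j$ and $\sum y_j^2$ equal $1+O(e^{-\kappa\ell})$. Since $y_1\ge\sum y_j^2/\sum y_j$, we get $E_o-E_e=O(e^{-\kappa\ell})$.

The remaining odd levels contribute at most $f(s,\ell)+s(E_o-E_e)$ to $\operatorname{Tr}e^{-s(H^+_\ell-E_e)}$. This suffices for $s\le\ell$, and the power inequality again covers $s\ge\ell$. Finally, $\Omega_o$ is simple, so spatial reflection forces its momentum to vanish. □

Put $\Delta(\ell)=E_o-E_e$ and $a_\ell=(\Omega_e,A\Omega_o)$. We choose $\Omega_o$ real, with $a_\ell\ge0$.

**Lemma 3.3.** *After $v_0$ has been increased, $a_\ell^2\ge1/2$ for all large $\ell$.*

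**Proof.** Let $\langle X\rangle_{s,\ell}$ be the periodic expectation of $X=A(0)A(r)$. Suppose that $s,\ell\in[L,2L]$ with $L\ge4(r+1)$. Whichever side is chosen as the circle, (3.4) gives
$$\langle X\rangle_{s,\ell}=\tfrac12\operatorname{Tr}(\Pi\hat X)+O(e^{-\kappa L/4}),$$
uniformly in $v$. The main term does not depend on the other side. Enlarging one side at a time, we find $|\langle X\rangle_{\ell,\ell}-\langle X\rangle_{L,L}|\le Ce^{-\kappa L/4}$ for all $\ell\ge L$.

Since $H^+_\ell\ge\kappa$ on the range of $\Pi^\perp$, we also have $|\langle X\rangle_{\ell,\ell}-a_\ell^2|\le e^{-\kappa r}+o(1)$ as $\ell\to\infty$. Choose $r$ large, then $L$ large, and finally $v_0$ by Lemma 3.1. □

### 3.3 The soliton mass

From now on $v\ge v_0$ is fixed, and constants may depend on it. Define
$$M=\liminf_{\ell\to\infty}\,\inf\operatorname{sp}H^-_\ell,\qquad m=\liminf_{\ell\to\infty}\,\inf\operatorname{sp}\bigl(H^+_\ell|_{\operatorname{Ran}\Pi^\perp}\bigr),\qquad \mu=\min(m,M).$$
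All three are at least $\kappa$.

Let $\gamma\in\Lambda$ be primitive with $\epsilon(\gamma)=1$ and $|\gamma|\ge\ell_*$. Suppose that the height $h=|\Lambda|/|\gamma|$ is at least $\kappa^{-1}\log|\gamma|$. Then (3.1) and (3.4) give
$$Z(\Lambda,\epsilon)=e^{-hE_e(|\gamma|)}\pm e^{-hE_o(|\gamma|)}+O(|\gamma|e^{-\kappa h}),\tag{3.6}$$
with the minus sign exactly when $\epsilon$ is non-trivial.

**Lemma 3.4.** *The number $M$ is finite. For all $M'<M$ and $\mu'<\mu$,*
$$\Delta(s)=O(e^{-M's}),\qquad |E_e(s)|+|E_o(s)|=O(e^{-\mu's}).\tag{3.7}$$

**Proof.** Take $\ell=s^5$. For $|s'-s|\le1$, (3.6) reads
$$Z^{-+}(s',\ell)=\ell\Delta(s')\bigl(1+O(e^{-\kappa s/2})\bigr)+O(e^{-\kappa\ell/2}).\tag{3.8}$$
The traces in (3.4) are bounded at time $\kappa^{-1}\log\ell$. By the definitions of $M$ and $m$, this implies $Z^{-+}(s,\ell)=O(e^{-M's})$ and $Z^{++}(s,\ell)=2+O(e^{-\mu's})$. Comparison with (3.8) and (3.6) proves (3.7).

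Next we prove a crude lower bound on $\Delta(s)$. Let $u_\pm$ be the positive and negative parts of $\Omega_o$ on the circle of length $s$. By (2.1) and Hölder's inequality, $\|u_\pm\|_4\le e^{Cs}$ and $\|u_\pm\|_1\ge e^{-C_1s}$. For $t=3C_1s$, the gap of $H_0$ gives
$$(u_+,e^{-tH_0}u_-)\ge\tfrac12e^{-2C_1s}.$$
The interaction integrated over time $t$ has $L^2$ norm $O(s^2)$. By (3.3) it exceeds $C_2s^4$ with probability at most $Ce^{-c\sqrt{C_2}\,s}$. Discard this event in the Feynman–Kac–Nelson formula. For large $C_2$ we obtain $(u_+,e^{-tH^+_s}u_-)\ge e^{-Cs^4}$.

Comparing the expectations of $e^{-tH_s^+}$ in $|\Omega_o|$ and in $\Omega_o$ gives
$$4(u_+,e^{-tH^+_s}u_-)\le e^{-tE_e}-e^{-tE_o}.$$
Hence $\Delta(s)\ge e^{-Cs^4}$, and the last term of (3.8) is negligible.

The trace $Z^{-+}(\cdot,\ell)$ is log-convex. So $\varphi=-\log\Delta$ satisfies
$$\varphi(s+1)-2\varphi(s)+\varphi(s-1)\le Ce^{-\kappa s/2}.$$
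Summing twice gives $\varphi(s)\le Cs$ along the integers. By (3.7), $M<\infty$. □

## 4 The soliton as a particle

### 4.1 Mass spectrum and soliton representation

Let $E_1(\ell,p)\le E_2(\ell,p)\le\dots$ be the eigenvalues of $H^-_\ell$ at momentum $p$. We write $x\wedge y=\min(x,y)$, and missing terms of a finite sequence count as $+\infty$.

**Theorem 4.1.** *Let $v\ge v_0$. There is a finite or infinite sequence*
$$M=M_1\le M_2\le\dots<M+\mu,$$
*with only finitely many terms below any $E<M+\mu$, which has the following properties.*

*(i) For each $E<M+\mu$ and all sufficiently large $\ell$,*
$$\Bigl|E_j(\ell,p)\wedge E-\sqrt{M_j^2+p^2}\wedge E\Bigr|\le\ell^{-1/8}$$
*for all $j$ and all $p\in(\pi/\ell)\mathbb Z$.*

*(ii) Let $n\ge1$ be the multiplicity of $M$ in the sequence. For some $\delta>0$,*
$$\Delta(\ell)=n\,\frac{2M}{\pi}K_1(M\ell)\bigl(1+O(e^{-\delta\ell})\bigr).$$

By (ii) and (3.6), the mass equals the surface tension defined by antiperiodic boundary conditions:
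$$M=-\lim_{s\to\infty}\frac1s\log\frac{Z^{-+}(s,s^2)}{Z^{++}(s,s^2)}.$$

**Theorem 4.2.** *Let $v\ge v_0$. There is an irreducible covariant representation $(\pi,U)$ of $(\mathfrak A,\alpha)$, with $U(t,x)=e^{i(tH-xP)}$ strongly continuous, which has the following properties.*

*(i) $H$ is affiliated with $\pi(\mathfrak A)''$. The joint spectrum of $(H,P)$ in $\{E<M+\mu\}$ is contained in the hyperbolas $E=\sqrt{M_j^2+p^2}$.*

*(ii) The lowest hyperbola has a non-zero spectral subspace in this region.*

*(iii) The limit $a=\lim a_\ell>0$ exists, and $\pi(A_x)\to\pm a$ weakly as $x\to\pm\infty$.*

Here $\pi(A)$ is the weak limit of space-time regularizations of $A$, whose existence is part of the proof. The numbers $\pm a$ are the values of the order parameter in the two vacua, that is, the limits of its expectations in $(\Omega_e\pm\Omega_o)/\sqrt2$.

### 4.2 Proof of Theorem 4.1

**The trace on a tilted torus.**

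**Lemma 4.3.** *Let $E^*<M+\mu$. For $\log^2\ell\le s\le\ell^{1/2}$, $|b|\le\ell$ and $\beta=\sqrt{s^2+b^2}$,*
$$\operatorname{Tr}\bigl(e^{-sH^-_\ell}e^{ibP}\bigr)=\frac{s\ell}{\beta}\Delta(\beta)+O(e^{-E^*s}).\tag{4.1}$$

**Proof.** The left side is $Z(\Lambda,\epsilon)$ for the generators $u=(0,\ell)$ and $w=(s,b)$, with $\epsilon(u)=-1$ and $\epsilon(w)=1$. Use a shortest vector $\gamma$ of $\Lambda$ as the spatial circle. Then $s\le|\gamma|\le2\sqrt{s\ell}$, and the height satisfies $\frac12s\ell^{1/4}\le h\le\ell$. Terms of order $e^{-ch}$ are therefore negligible. Powers of $\ell$ are $e^{o(s)}$.

If $\epsilon(\gamma)=-1$, then $Z\le\operatorname{Tr}e^{-hH^-_{|\gamma|}}$ is negligible by (3.4). If $\epsilon(\gamma)=1$, then (3.6) and (3.7) give
$$Z=h\Delta(|\gamma|)+O(e^{-E^*s}).$$
For $\gamma=\pm w$ this is (4.1).

The vectors $w+2ku$ with $k\neq0$ have length at least $\ell$. So any other $\gamma$ with $\epsilon(\gamma)=1$ has time component at least $2s$ in modulus. Then $Z=O(e^{-E^*s})$, because $2M>E^*$.

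Finally, if $\gamma\ne\pm w$, then $\beta^2\ge\beta|\gamma|\ge s\ell$. In that case the main term of (4.1) is also negligible. □

Taking Fourier coefficients in $b$ gives, uniformly in $p$ and in the same range of $s$,
$$\sum_je^{-sE_j(\ell,p)}=F(s,p)+O(e^{-E^*s}),\qquad F(s,p)=\frac s2\int_{\mathbb R}\cos(pb)\frac{\Delta(\beta)}\beta\,db.\tag{4.2}$$
The function $F$ does not depend on $\ell$.

**From traces to eigenvalues.**

**Lemma 4.4.** *Fix $0<E'<E^*$ and $C_0$. Let $(\lambda_j)$ and $(\lambda_j')$ be non-decreasing sequences of non-negative numbers. Suppose that, for $\ell^{1/8}\le s\le\ell^{1/2}$, the sums $\sum e^{-s\lambda_j}$ and $\sum e^{-s\lambda'_j}$ are at most $C_0$ and differ by at most $C_0e^{-E^*s}$. Then, for $\ell$ large independently of the sequences:*

*(a) $|\lambda_j\wedge E'-\lambda_j'\wedge E'|\le\ell^{-1/8}$ for all $j$.*

*(b) If both sequences avoid a fixed neighbourhood of $E'$, then for $0\le s\le\frac12\ell^{1/2}$,*
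$$\Bigl|\sum_{\lambda_j<E'}e^{-s\lambda_j}-\sum_{\lambda'_j<E'}e^{-s\lambda'_j}\Bigr|\le e^{-c\ell^{1/2}}.$$

**Proof.** Fix $E''\in(E',E^*)$ and $\tau>0$ with $2e\cdot e^{-\tau(E^*-E'')}\le\frac12$. Put $N=\lfloor\ell^{1/2}/2\tau\rfloor$. For $0\le E\le E''$ put $k_0=\lceil Ne^{-\tau E}\rceil$.

Let $Q_E(\lambda)$ be the probability of at least $k_0$ successes in $N$ independent trials with success probability $e^{-\tau\lambda}$. By inclusion–exclusion,
$$Q_E(\lambda)=\sum_{k=k_0}^Nc_ke^{-k\tau\lambda},\qquad |c_k|=\binom{k-1}{k_0-1}\binom Nk\le\bigl(2e\cdot e^{\tau E''}\bigr)^k.$$
Hence, for $0\le s\le\frac12\ell^{1/2}$, the sums of $e^{-s\lambda}Q_E(\lambda)$ over the two sequences differ by at most $2C_02^{-k_0}$.

Let $\frac12\ell^{-1/8}\le\eta\le1$. Hoeffding's inequality gives
$$|Q_E(\lambda)-1_{[0,E]}(\lambda)|\le e^{-c\eta^2N}\qquad(|\lambda-E|\ge\eta).$$
A union bound gives $Q_E(\lambda)\le e^{-k_0\tau(\lambda-E)/2}$ for $\lambda\ge E+2/\tau$. Moreover, each sequence has $\sum e^{-\ell^{1/8}\lambda_j}\le C_0$. So the sum of $|Q_E-1_{[0,E]}|$ over its terms with $|\lambda_j-E|\ge\eta$ is at most $e^{-c'\eta^2N}$.

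Taking $E=E'$ and $\eta$ fixed proves (b). Taking $\eta=\frac12\ell^{-1/8}$ gives
$$\#\{\lambda_j\le E-\eta\}\le\#\{\lambda_j'\le E+\eta\}+o(1).$$
The error can be dropped because both counts are integers. Exchanging the sequences proves (a). □

**Zero momentum.** By (4.2), the lemma applies to the sequences $E_j(\ell,0)$ and $E_j(\ell',0)$ whenever $\ell\le\ell'\le2\ell$. The errors in (a) are summable under repeated doubling. So $E_j(\ell,0)\wedge E'$ converges uniformly in $j$, for each $E'<M+\mu$. This defines the $M_j$.

The spectrum is discrete at fixed $\ell$, so only finitely many $M_j$ lie below any $E<M+\mu$. The ground state of $H^-_\ell$ has momentum $0$, so $M_1=M$.

Now fix $E'\in(M,M+\mu)$ distinct from all $M_j$. Sum (b) over successive doublings, starting at $\ell=s^3$. The levels above $E'$ are separated from it, and contribute $O(e^{-E's})$ by (3.4). With (4.2) we obtain
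$$F(s,0)=\sum_{M_j<E'}e^{-sM_j}+O(e^{-E's}).\tag{4.3}$$

**The dispersion relation.** We use the classical integral
$$\frac s2\int_{\mathbb R}\cos(pb)\,\frac{2M}{\pi\beta}K_1(M\beta)\,db=e^{-s\sqrt{M^2+p^2}}.$$
Put
$$D(\beta)=\Delta(\beta)-\sum_{M_j<E'}\frac{2M_j}{\pi}K_1(M_j\beta).$$
By (4.3), $I(s)=\int_{\mathbb R}\beta^{-1}D(\beta)\,db$ is $O(s^{-1}e^{-E's})$. Abel's formula, which here is an application of Fubini's theorem, gives
$$D_1(s):=\int_s^\infty D(\beta)\,d\beta=\frac1\pi\int_s^\infty\frac{t\,I(t)}{\sqrt{t^2-s^2}}\,dt=O(e^{-E's}).\tag{4.4}$$
Integration by parts gives
$$\int_{\mathbb R}(\cos pb-1)\frac{D(\beta)}\beta\,db=\int_{\mathbb R}\partial_b\Bigl(\frac{\cos pb-1}b\Bigr)D_1(\beta)\,db=O(p^2s\,e^{-E's}).$$
Consequently
$$F(s,p)=\sum_{M_j<E'}e^{-s\sqrt{M_j^2+p^2}}+O\bigl((1+p^2)s^2e^{-E's}\bigr).$$

By (2.1), only momenta $|p|\le C\ell$ can carry levels below $M+\mu$. For these momenta the polynomial factor is $e^{o(s)}$ when $s\ge\ell^{1/8}$. We may therefore apply Lemma 4.4 (a) to $E_j(\ell,p)$ and the finite sequence $\sqrt{M_j^2+p^2}$. Since $E'$ can be taken arbitrarily close to $M+\mu$, this proves (i).

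**Tunnelling.** Choose $E'>M$ below all masses other than $M$. By (4.1) at $b=0$, the function $\Delta$ is non-increasing on $[s-1,s+1]$ up to $O(e^{-E's})$. Up to the same error, $\Delta(s)$ lies between its averages over $[s,s+\eta]$ and $[s-\eta,s]$.

By (4.4), these averages equal
$$n\frac{2M}\pi K_1(Ms)\bigl(1+O(\eta)\bigr)+O(\eta^{-1}e^{-E's}).$$
The choice $\eta=e^{-(E'-M)s/2}$ proves (ii). □

### 4.3 Proof of Theorem 4.2

We must localize the soliton uniformly in $\ell$, since otherwise it could escape to infinity. Write $\operatorname{Tr}_\ell$ for the trace on $\mathcal H_\ell^-$, with $H$ read as $H_\ell^-$. The symbol $O(\ell^{-\infty})$ means smaller than every power of $\ell$.

**Cutting the circle.** Fix $\chi_1,\dots,\chi_k\in C_0^\infty(-\infty,M+\mu)$, and consider a word
$$W=\chi_1(H)A_{x_1}\cdots\chi_k(H)A_{x_k}.$$
Let $J_1,J_2$ be adjacent intervals of lengths $\ell_1,\ell_2\in[\ell,8\ell]$. Suppose that all $x_i$ lie in these intervals, at distance at least $\ell/4$ from their endpoints. Suppose also that $J_\nu$ contains an even number $n_\nu$ of them. Let $W_\nu$ be obtained from $W$ by deleting the factors $A_{x_i}$ with $x_i\notin J_\nu$.

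**Lemma 4.5.** *Uniformly in the positions and lengths,*
$$\operatorname{Tr}_{\ell_1+\ell_2}W=a_{\ell_2}^{n_2}\operatorname{Tr}_{\ell_1}W_1+a_{\ell_1}^{n_1}\operatorname{Tr}_{\ell_2}W_2+O(\ell^{-\infty}).\tag{4.5}$$

**Proof.** Put $q=\lceil\kappa^{-1}\log(16\ell)\rceil$. First replace each $\chi_i(H)$ by $e^{-s_iH}$, with $q\le s_i\le q+\ell^{1/2}$. Use the circle of length $s=\sum s_i$ as space.

The slab over $J_\nu$, with its insertions, is then an operator $S_\nu$ on $\mathcal H^+_s$. It commutes with $\Theta$. It has bounded norm, because $\ell|E_e(s)|\le C$. It begins and ends with a factor $e^{-\ell H_s^+/5}$. By (3.4) it therefore equals $\Pi S_\nu\Pi=\operatorname{diag}(y_\nu,z_\nu)$ up to $O(e^{-c\ell})$ in trace norm.

The full antiperiodic trace is $\operatorname{Tr}(\Theta S_1S_2)$. The periodic and antiperiodic traces of $W_\nu$ on the circle of length $\ell_\nu$ are $\operatorname{Tr}S_\nu$ and $\operatorname{Tr}(\Theta S_\nu)$. Now use
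$$y_1y_2-z_1z_2=\tfrac12(y_1-z_1)(y_2+z_2)+\tfrac12(y_1+z_1)(y_2-z_2).$$
Up to $O(e^{-c\ell})$, it shows that $\operatorname{Tr}_{\ell_1+\ell_2}W$ is half the sum of the traces of $W$ on
$$\mathcal H^-_{\ell_1}\otimes\mathcal H^+_{\ell_2}\qquad\text{and}\qquad\mathcal H^+_{\ell_1}\otimes\mathcal H^-_{\ell_2}.$$
On these spaces $H$ is the sum of the two Hamiltonians, and $A_{x_i}$ acts on the factor to which $x_i$ belongs.

We extend this identity to the $\chi_i$. Write $\chi_i(E)=e^{-qE}g_i(e^{-E})$. The $j$-th derivative of $g_i$ on $[0,1]$ is $O(\ell^C\log^j\ell)$, with $C$ independent of $j$. By Jackson's theorem, there are polynomials of degree at most $\ell^{1/2}$ that approximate $g_i$ on $[0,1]$ within $O(\ell^{-\infty})$.

On all three Hilbert spaces $H\ge0$ and $\operatorname{Tr}e^{-qH}\le C$. So the approximation of $\chi_i(H)$ holds in trace norm. The polynomial coefficients are at most $e^{C\ell^{1/2}}$, and the error $e^{-c\ell}$ absorbs them.

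Finally, the support of $\chi_i$ forces the periodic factor into its two lowest states. Thus $\chi_i(H)=\chi_i(H^-)\otimes\Pi+O(e^{-c\ell})$ in trace norm. On the periodic circle of length $\ell_\nu$, the matrix $\Pi A_x\Pi$ is off-diagonal with entries $a_{\ell_\nu}$, independently of $x$. This gives (4.5). □

The lemma extends linearly to words containing a difference $A_x-A_y$. If $x,y\in J_1$, the second term of (4.5) cancels. If $x,y\in J_2$, the first term cancels.

In particular, let $W$ be an even word that contains a difference and has all its positions in $[-\ell/4,\ell/4]$. Take $J_1=[-\ell/2,\ell/2]$ and iterate. The limit $\operatorname{Tr}_\infty W=\lim_{\ell'\to\infty}\operatorname{Tr}_{\ell'}W$ exists, and
$$\operatorname{Tr}_\infty W=\operatorname{Tr}_\ell W+O(\ell^{-\infty}).\tag{4.6}$$

**Localizing the soliton.** Choose $\chi,\tilde\chi\in C_0^\infty$ with values in $[0,1]$, such that $\chi=1$ near $M$ and $\tilde\chi\chi=\chi$. Let their supports lie below $M+\mu$ and below all masses other than $M$. Abbreviating $\chi(H)$ by $\chi$, set
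$$B=\chi\,(A_R-A_{-R})\,\chi .$$

We claim that $\liminf_{\ell\to\infty}\|B\|>0$ if $R$ is large. First take $\ell=8R$. Cutting this circle into halves, (4.5) and Lemma 3.3 give
$$\operatorname{Tr}_\ell(\chi^2A\chi^2A)\ge a_{\ell/2}^2\operatorname{Tr}_{\ell/2}\chi^4-o(1)\ge\tfrac13 .$$
Antiperiodicity gives
$$2A=\sum_{j=0}^3\bigl(A_{2Rj}-A_{2R(j+1)}\bigr).$$
By translation invariance and the triangle inequality for the Hilbert–Schmidt norm, $\operatorname{Tr}_\ell B^2\ge1/12$.

By (3.4), the rank of $B$ is at most a power of $\ell$. So $\operatorname{Tr}_\ell B^4\ge\ell^{-C}$, and (4.6) gives $\operatorname{Tr}_\infty B^4>0$ for large $R$. Since $\operatorname{Tr}_\infty B^2<\infty$ and $\|B\|^2\ge\operatorname{Tr}B^4/\operatorname{Tr}B^2$, the claim follows. Fix such an $R$.

**The order parameter far away.** Put $\|X\|_{2,\infty}^2=\operatorname{Tr}_\infty X^*X$. For large $x$ and $x\le x'\le2x$ we claim that
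$$\begin{aligned}
\|\tilde\chi(A_x-A_{x'})B\|_{2,\infty}&=O(x^{-\infty}),\\
\|\tilde\chi(A_x+A_{-x})B\|_{2,\infty}&=O(x^{-\infty}),\\
\|\tilde\chi A_x\tilde\chi A_xB-a_{7x}^2B\|_{2,\infty}&=O(x^{-\infty}).
\end{aligned}\tag{4.7}$$

By (4.6) we may compute on the circle of length $8x$, where $A_{-x}=-A_{7x}$. Cut it into $J_1=[-x/2,x/2]$ and $J_2=[x/2,15x/2]$. The second term of (4.5) always cancels, because $B$ contains a difference in $J_1$.

In the first two lines there is also a difference in $J_2$, so the first term cancels as well. In the third line, expanding the square gives $(a_{7x}^4-2a_{7x}^4+a_{7x}^4)\operatorname{Tr}_xB^2=0$. This proves (4.7).

**The representation.** Consider the $C^*$-algebra of bounded families $(X_\ell)$ of operators on $\mathcal H^-_\ell$, modulo those tending to $0$ in norm as $\ell\to\infty$. By Subsection 2.2, the crossed product $\mathfrak A\rtimes_\alpha\mathbb R^2$ maps homomorphically into this algebra. Its range $\mathfrak B$ is the closed span of the elements $Xf(H,P)$, with $X\in\mathfrak A$ and $f\in C_0(\mathbb R^2)$.

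By Theorem 4.1, bounded energy below $M+\mu$ implies bounded momentum. So $\chi$ and $\tilde\chi$ belong to $\mathfrak B$.

Let $A^g=\int g(z)\alpha_z(A)\,dz\in\mathfrak A$, where $g$ runs through a smooth approximate identity. For compactly supported $f,f'$, the operators $f(H,P)A^gf'(H,P)$ converge in norm to $f(H,P)Af'(H,P)$, uniformly in $\ell$. Hence $B$ and the operators in (4.7) belong to $\mathfrak B$. Their norms in $\mathfrak B$ are at most their norms $\|\cdot\|_{2,\infty}$.

Since $B\ne0$ in $\mathfrak B$, some irreducible representation of $\mathfrak B$ does not annihilate it. This representation comes from an irreducible covariant pair $(\pi,U)$. The convergence just noted also shows that $\pi(A)=\text{w-}\lim\pi(A^g)$ exists.

Let $f$ have compact support in $\{E<M+\mu\}$, disjoint from the hyperbolas. By Theorem 4.1, $f(H,P)=0$ in $\mathfrak B$. This gives the spectral assertion in (i), and in particular $H\ge M$. Since $B\neq0$, we have $\chi(H)\ne0$, which gives (ii).

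By the Borchers–Arveson theorem [BR, Thm. 3.2.46], a time evolution with semibounded generator has a canonical implementation $U_0(t)$ inside $\pi(\mathfrak A)''$. Being canonical, it commutes with $U$. So $e^{itH}U_0(t)^*$ commutes with both $\pi$ and $U$, and is a scalar. Thus $H$ is affiliated with $\pi(\mathfrak A)''$.

**The topological charge.** By the first two lines of (4.7), $\tilde\chi\pi(A_x)B$ converges in norm to $\pm T$ as $x\to\pm\infty$, for some operator $T$.

Let $N$ be a weak limit point of $\pi(A_x)$ as $x\to+\infty$. By locality it lies in the centre of $\pi(\mathfrak A)''$, so it commutes with $H$. Therefore $NB=\tilde\chi NB=T$. Spatial translates of $N$ are again limit points, and so
$$N\pi(X)U(t,y)B=\pi(X)U(t,y)T\qquad(X\in\mathfrak A).$$
By irreducibility, the ranges of the operators $\pi(X)U(t,y)B$ span a dense subspace. So the limit point $N$ is unique. It therefore commutes with $U$, and is a scalar. The same argument shows that the limit at $-\infty$ is $-N$.

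The third line of (4.7) now gives $N^2B=\lim a_{7x}^2B$. Hence $a=\lim a_\ell$ exists and $N=\pm a$. By Lemma 3.3, $a^2\ge1/2$. Composing $\pi$ with $\phi\to-\phi$ if necessary, we obtain (iii). □

## 5 Outlook

The assumption that $v$ is large enters only through Lemma 3.1, which supplies inequalities on finitely many fixed tori. We expect the conclusions to hold throughout the two-phase region, but we have not proved this.

We have not determined the masses $M_j$ or their multiplicities. Semiclassical analysis predicts $n=1$, and one further mass near $M+\sqrt3/2$ coming from the shape mode of the kink. We have also not shown that $\pi$ is locally normal, or that it is equivalent to the representation of [F].

Our description of the spectrum stops at energy $M+\mu$. The tensor product identity in the proof of Lemma 4.5 does not use this restriction, so it may be useful for soliton–meson scattering.
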